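# Positive entropy measure rigidity for arbitrary groups of automorphisms of tori and solenoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Einsiedler and Lindenstrauss described, up to zero entropy, the ergodic measures of a commutative action by automorphisms of a solenoid without virtually cyclic factors. We remove both hypotheses. For every countable group of affine automorphisms, every ergodic measure is, up to finite index, built from a Haar layer, a layer of rank one actions, and a quotient of zero entropy. We deduce a necessary and sufficient condition for the Einsiedler–Lindenstrauss conclusion to hold for a group of automorphisms. The proof is Fourier analytic and does not use their theorem.

## 1. Introduction

A *solenoid* is a compact connected abelian group $X$ whose dual embeds in a finite-dimensional rational vector space. Tori are examples. A *subsolenoid* is a closed connected subgroup. Ergodic measures are always invariant probability measures, and finite groups count as virtually cyclic.

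### Previous results

Let a group $\Gamma$ act on $X$. Say that an ergodic measure $\mu$ has **property (R)** if there are a finite index subgroup $\Lambda'$, a decomposition $\mu=\frac1J\sum_j\mu_j$ into mutually singular $\Lambda'$-ergodic measures, and closed $\Lambda'$-invariant subgroups $G_j$ such that:

- $\mu_j$ is invariant under translation by $G_j$;
- every element of $\Lambda'$ has zero entropy on $(X/G_j,\mu_j)$;
- $\Gamma$ permutes the pairs $(\mu_j,G_j)$.

The following theorem extends work of Rudolph [R], Johnson [J] and Katok–Spatzier [KS].

**Theorem** (Einsiedler–Lindenstrauss [EL, Theorem 1.3]). *If $\mathbb Z^d$ acts by automorphisms on a solenoid with no virtually cyclic factor, then every ergodic measure has property (R).*

To my knowledge this is the most general result of its kind for solenoids. There are three related lines of work.

- Wang [W] treats commuting automorphisms of nilmanifolds. A virtually cyclic factor remains an obstruction in his theorem.
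- For non-commutative groups, [BFLM], [BQ] and [HS] obtain stronger conclusions, with no entropy assumption, under semisimplicity hypotheses on the Zariski closure.
- Hochman has extended the equidistribution theorems of Host [Hos] and Johnson–Rudolph [JR] to pairs of toral endomorphisms; see [Ho2, §1.4]. For non-commuting pairs he assumes total irreducibility, expansion conditions, and multiplicative independence of the two spectra.

### New results

Write $M=\widehat X$ as a group of row vectors with $\mathbb Z^m\subset M\subset\mathbb Q^m$, and let $V=\mathbb Q^m$ be the space of columns. Subsolenoids correspond to subspaces $W\subset V$, by taking the annihilator of $M\cap W^\perp$.

The linear part of an affine automorphism $g$ is a rational matrix, also written $g$. The function $\xi\circ g$ is a unimodular multiple of the character $\xi g$. Affine maps act on vectors and subgroups through their linear parts.

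Given a group $\Gamma$ of affine automorphisms, take the Zariski closure of its linear parts. Let $\Lambda\subset\Gamma$ be the preimage of the identity component. It is a normal subgroup of finite index.

A rational $\Lambda$-module, or the corresponding solenoid, has **rank one** if $\Lambda$ acts on it through a virtually cyclic group and some element has no root of unity as an eigenvalue on it.

**Theorem 1.** *Let $\Gamma$ be any countable group of affine automorphisms of a solenoid $X$. Let $\mu$ be $\Gamma$-ergodic, and let $\mu=\frac1J\sum_j\mu_j$ be its decomposition into $\Lambda$-ergodic components. There are $\Lambda$-invariant subsolenoids $G_j\subset Y_j\subset X$ such that:*

1. *$\mu_j$ is invariant under translation by $G_j$;*
2. *$Y_j/G_j$ is a finite, possibly empty, sum of $\Lambda$-invariant subsolenoids of rank one;*
3. *every element of $\Lambda$ has zero entropy on $(X/Y_j,\mu_j)$;*
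4. *$\Gamma$ permutes the triples $(\mu_j,G_j,Y_j)$.*

There is no assumption of commutativity, semisimplicity, irreducibility, finite generation or rank. For $\mathbb Z^d$, the theorem covers all the actions excluded in [EL].

**Theorem 2.** *If no composition factor of the $\Lambda$-module $V$ has rank one, then every $\Gamma$-ergodic measure has property (R). If $\Gamma$ consists of automorphisms, the converse also holds.*

This contains the theorem of [EL]. Indeed, let $\Gamma$ be commutative. Each $\Gamma$-composition factor of $V$ is a quotient of $V$, and it is a number field on which $\Gamma$ acts by multiplications. If one of its $\Lambda$-composition factors has rank one, then $\Gamma$ acts on this quotient through a virtually cyclic group.

The disjointness criterion in [EL, Corollary 1.4] also extends. The group may be non-commutative, and the second system may have rank one factors and any invariant measure.

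**Corollary 3.** *Let $\Gamma$ act by automorphisms on solenoids $X_1,X_2$, with modules $V_1,V_2$, and define $\Lambda$ using the product action. Suppose that no $\Lambda$-composition factor of $V_1$ is virtually cyclic or occurs in $V_2$. Then every invariant probability measure on $X_1\times X_2$ whose first marginal is Haar measure is a product measure.*

As in [EL], measures of zero entropy are not classified.

### Method

The main step concerns a measure invariant under a single map. We write $\widehat\nu(\xi)=\int\xi\,d\nu$.

Call $A\in\mathrm{GL}_m(\mathbb Q)$ *nondegenerate* if no ratio of two distinct eigenvalues is a root of unity. Every invertible matrix has a nondegenerate power.

Call a nonzero $F\in\mathbb Q[z]$ *$A$-resonant* if each root $\beta$ satisfies one of the following:

- $\beta$ is a root of unity and a simple root of $F$;
- $\beta^a=\alpha^b$ for nonzero integers $a,b$ and an eigenvalue $\alpha$ of $A$ that is not a root of unity.

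This class is closed under taking divisors and least common multiples, and under $F(z)\mapsto F(z^r)$.

**Theorem 4.** *Let $A$ be an affine automorphism of $X$ with nondegenerate linear part, and let $\nu$ be $A$-ergodic. There is an $A$-invariant subspace $N=N(\nu)\subset V$ with the following properties.*

*(a) A character $\xi$ is measurable for the Pinsker algebra of $(\nu,A)$ if and only if $\xi N=0$. No eigenvalue of $A$ on $N$ is a root of unity.*

*(b) For every nondegenerate automorphism $B$ of $X$ there is an $A$-resonant polynomial $F$ such that $\xi F(B)N=0$ whenever $\xi\in M$ satisfies*
$$\limsup_{L\to\infty}\frac1L\sum_{n=0}^{L-1}|\widehat\nu(\xi B^n)|>0.\tag{1}$$

Here $B$ need not commute with $A$ or preserve $\nu$. We show that the frequencies of large Fourier coefficients, restricted to the stable directions that carry entropy, lie in a closed countable set (§§2–3). A linear recurrence can visit this set with positive density only through resonance (§4). Sections 5 and 6 deduce the other results.

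The use of Fourier transforms of conditional measures follows Host [Hos] and Hochman [Ho1]. The recurrence argument in Lemma 6 is of the kind used in [KS] and [EL, §7.2]. The counting of scales in Proposition 8 is in the spirit of the Erdős–Kahane argument.

## 2. Stable directions

Let $p$ range over the primes and $\infty$, with $\mathbb Q_\infty=\mathbb R$ and standard additive characters $e_p$.

We use finite products of finite-dimensional $\mathbb Q_p$-vector spaces for distinct $p$, with the maximum norm. A *subspace* of such a product is a product of subspaces. Its dimension is the sum of their dimensions. We identify the Pontryagin dual with the product of the linear duals, by $\langle t,u\rangle=\prod_p e_p(t_pu_p)$. The character $t$ is trivial on a subspace exactly when all the functionals $t_p$ vanish on it.

Let $q$ be the characteristic polynomial of a nondegenerate matrix, and let $r\ge1$. The map $z\mapsto z^r$ is injective on the roots of $q$ and has nonzero derivative there. By Hermite interpolation,
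$$z\text{ is congruent modulo }q(z)\text{ to a rational polynomial in }z^r.\tag{2}$$

Let $\mathbb A$ be the adeles. By adelic duality, the formula $\xi(\iota v)=\prod_pe_p(\xi v_p)$ defines a continuous open surjection $\iota:\mathbb A^m\to X$ that commutes with automorphisms. Its kernel is $\mathbb Q^m+K$, where $K=\prod_{p<\infty}K_p$ is a closed subgroup of $\prod_{p<\infty}\mathbb Z_p^m$. The group $K$ is open in $\ker\iota$. It consists of the kernel elements with zero real component, so it is invariant under automorphisms.

Fix $A$ and $\nu$ as in Theorem 4 until the end of §4. Put
$$U_p=\{v\in\mathbb Q_p^m:A^nv\to0\text{ as }n\to+\infty\},\qquad U=\prod_pU_p.$$
Only finitely many $U_p$ are nonzero.

**Lemma 5.** *The map $\iota$ is injective on $U$. If $x,y\in X$ are forward asymptotic under $A$, then $y-x\in\iota(U)$.*

*Proof.* Only the linear part of $A$ matters. If $u\in U\cap\ker\iota$, then $A^nu\in K$ for large $n$, and hence for all $n\in\mathbb Z$. So the full orbit of $u$ is bounded, and $u=0$.

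Suppose $A^nz\to0$ in $X$. Choose lifts $w_n\to0$ of $A^nz$ in $\mathbb A^m/K$. The kernel of $\mathbb A^m/K\to X$ is discrete, so $Aw_n=w_{n+1}$ for large $n$. Thus $z=\iota(w)$ for some $w$ with $A^nw\to0$ modulo $K$. In particular $w_\infty\in U_\infty$.

For finite $p$, the forward orbit of $w_p$ is bounded. Hence $w_p=u_p+c_p$, where $u_p\in U_p$ and $c_p$ lies in the subspace belonging to the eigenvalues of absolute value one. On that subspace $A$ generates a relatively compact group. So $c_p$ is a limit point of $A^nw_p$, which gives $c_p\in K_p$. Therefore $w\in U+K$. ∎

We identify $U$ with $\iota(U)$, keeping the topology of $U$. This identification is a Borel isomorphism.

We use the following form of the Rokhlin–Sinai theorem [BHR, Lemmas 3 and 4]. *For an ergodic measure of a homeomorphism $A$ of a compact metric space, there is a countably generated $\sigma$-algebra $\mathcal C$ such that $A^{-1}\mathcal C\subset\mathcal C$, any two points of an atom are forward asymptotic, and $\bigcap_kA^{-k}\mathcal C$ is the Pinsker algebra modulo null sets.*

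For $k\in\mathbb Z$, let $\nu_x^k$ be the conditional measures of $\nu$ for $\mathcal C_k=A^{-k}\mathcal C$, and put
$$d\lambda_k(x,y)=d\nu_x^k(y)\,d\nu(x).$$
Both marginals of $\lambda_k$ equal $\nu$, and $(A\times A)_*\lambda_{k+1}=\lambda_k$. By Lemma 5, $y-x\in U$ for $\lambda_k$-almost every $(x,y)$.

**Lemma 6.** *There is an $A$-invariant subspace $P\subset U$ such that:*

*(i) $y-x\in P$ holds $\lambda_k$-almost everywhere, for all $k$;*

*(ii) if $t\in\widehat P\setminus\{0\}$, and a bounded measurable $w\ge0$ satisfies $\int w(x)|\langle t,y-x\rangle-1|^2\,d\lambda_k=0$ for all $k$, then $w=0$ almost everywhere.*

*Proof.* We first show that every closed subgroup $H\subset U$ lies at finite Hausdorff distance from a subspace.

Let $W_\infty$ be the span of the real projection of $H$. The closure of its non-Archimedean projection is a product of closed $\mathbb Z_p$-modules. Each of these is the sum of a vector subspace $W_p$ and a compact module, because an unbounded closed $\mathbb Z_p$-module contains a line. So $H$ lies in a bounded neighbourhood of $W=\prod_pW_p$.

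Conversely, choose elements of $H$ whose real parts form a basis of $W_\infty$. Their integer combinations have bounded non-Archimedean parts. Given a point of $W$, approximate its non-Archimedean part by that of an element of $H$. Then correct the real part by such an integer combination. The total error is uniformly bounded, as required.

Now let $P_x$ be the closed subgroup of $U$ generated by the supports of the laws of $y-x$ under $\nu_x^k$, for $k\in\mathbb Z$. The map $x\mapsto P_x$ is measurable for the compact metrizable Chabauty topology, and $P_{Ax}=AP_x$. By Poincaré recurrence, almost every $P_x$ is a limit of groups $A^{n_i}P_x$ with $n_i\to+\infty$. Since $A$ contracts $U$, these groups lie within Hausdorff distance $o(1)$ of subspaces. A limit of subspaces is a subspace. Hence $P_x$ is almost surely a subspace.

Choose a subspace $P$ of minimal dimension such that $E=\{x:P_x\subset P\}$ has positive measure. For some $r\ge1$ we have $\nu(E\cap A^rE)>0$, and minimality gives $A^rP=P$. By (2), $AP=P$. Ergodicity now gives $\nu(E)=1$, which proves (i).

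In (ii), for almost every $x$ with $w(x)>0$, the character $t$ is trivial on $P_x$. Then $P_x$ lies in the proper subspace $\prod_p\ker t_p$ of $P$. By minimality, this happens only on a null set. ∎

Let $N\subset V$ be the annihilator of $\{\xi\in\mathbb Q^m:\xi|_P=0\}$. It is the smallest rational subspace with $P_p\subset N\otimes\mathbb Q_p$ for all $p$, and it is $A$-invariant.

*Proof of Theorem 4(a).* A character $\xi$ is Pinsker measurable exactly when $\xi(x)=\xi(y)$ holds $\lambda_k$-almost everywhere for all $k$. By Lemma 6, this is equivalent to $\xi|_P=0$, that is, to $\xi N=0$.

The generalized eigenspaces of $A$ for eigenvalues other than roots of unity sum to a rational subspace. Its completions contain the spaces $U_p$, so it contains $N$. ∎

If $P=0$, part (b) is trivial. We assume $P\ne0$ in §§3–4.

## 3. Large Fourier coefficients are sparse

For $t\in\widehat P$, define
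$$f_k^t(x)=\int\langle t,x-y\rangle\,d\nu_x^k(y),\qquad \Phi_k(t)=\int f_k^t\,d\nu.$$
Then $|f_k^t|\le1$. The function $\Phi_k$ is the Fourier transform of a probability measure on $P$, and
$$\Phi_{k+j}(t)=\Phi_j(tA^{-k}).\tag{3}$$

Let $k\le l$. For $\lambda_k$-almost every $(x,y)$ we have $\nu_x^l=\nu_y^l$, and therefore
$$f_l^t(y)=\langle t,y-x\rangle f_l^t(x).\tag{4}$$
Integrating against $\lambda_k$ gives $\Phi_l(t)=\int f_l^t\,\overline{f_k^t}\,d\nu$. Consequently
$$\|f_k^t\|_2^2=\Phi_k(t),\qquad \|f_k^t-f_l^t\|_2^2=\Phi_k(t)-\Phi_l(t).\tag{5}$$
Jensen's inequality also gives
$$\|f_k^t-f_k^{t'}\|_2^2\le2-2\Phi_k(t-t').\tag{6}$$

By (5), the functions $\Phi_k$ decrease as $k\to+\infty$ to a function $\Phi:\widehat P\to[0,1]$. It is positive definite, upper semicontinuous and $A$-invariant, and $\Phi(0)=1$.

For $\xi\in M$ we have $\Phi_k(\xi|_P)=\|\mathbb E(\xi\mid\mathcal C_k)\|_2^2$. Hence
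$$\Phi(\xi|_P)\ge|\widehat\nu(\xi)|^2.\tag{7}$$

For $\varepsilon>0$ put $D_\varepsilon=\{t:\Phi(t)\ge\varepsilon\}$. This set is closed and $A$-invariant.

Since $A$ contracts $\widehat P$, there is a symmetric compact set $\Omega\subset\widehat P\setminus\{0\}$ with $\bigcup_k\Omega A^k=\widehat P\setminus\{0\}$. We call $k$ a *scale* of $t$ if $t\in\Omega A^k$.

**Lemma 7.** *For each $\varepsilon>0$ there are a constant $C$ and sets $I(t)\subset\mathbb Z$ of size at most $C$, for $t\in D_\varepsilon$, with the following property. For distinct $t,t'\in D_\varepsilon$, every scale of $t-t'$ belongs to $I(t)\cup I(t')$.*

*Proof.* We claim that there is an integer $R\ge1$ such that, whenever $t,t'\in D_\varepsilon$ and $t-t'\in\Omega$, the function $\Phi_{-R}-\Phi_R$ is at least $1/R$ at $t$ or at $t'$.

Suppose not. For each $j$ choose $t_j,t_j'\in D_\varepsilon$ with $s_j=t_j-t_j'\in\Omega$, such that $\Phi_{-j}-\Phi_j<1/j$ at both points. Put $\varphi_j=f_j^{t_j}$ and $\varphi_j'=f_j^{t_j'}$. By (3), (5) and (6),
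$$\|\varphi_j-\varphi_j'\|_2\le\frac2{\sqrt j}+\sqrt{2-2\Phi_0(s_jA^j)}\longrightarrow0.$$

Fix $k$ and let $j\ge k$. By (4), for $\lambda_k$-almost every $(x,y)$,
$$|\varphi_j(x)|\,|\langle s_j,y-x\rangle-1|\le|\varphi_j(y)-\varphi_j'(y)|+|\varphi_j(x)-\varphi_j'(x)|.$$
Hence
$$\int|\varphi_j(x)|^2\,|\langle s_j,y-x\rangle-1|^2\,d\lambda_k\le4\|\varphi_j-\varphi_j'\|_2^2\longrightarrow0.$$

Pass to a subsequence along which $s_j\to s\in\Omega$ and $|\varphi_j|^2\to w$ weakly in $L^2(\nu)$. Then $0\le w\le1$, and $\int w\,d\nu\ge\varepsilon$ by (5). Dominated convergence lets us replace $s_j$ by $s$ in the last integral. We obtain
$$\int w(x)|\langle s,y-x\rangle-1|^2\,d\lambda_k=0\quad\text{for every }k.$$
Since $s\ne0$, this contradicts Lemma 6(ii). The claim follows.

Now put
$$I(t)=\{k:\Phi_{k-R}(t)-\Phi_{k+R}(t)\ge1/R\}.$$
The sequence $\Phi_k(t)$ is monotone with values in $[0,1]$, so $|I(t)|\le2R^2$. If $k$ is a scale of $t-t'$, apply the claim to $tA^{-k}$ and $t'A^{-k}$, and use (3). ∎

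**Proposition 8.** *The set $D_\varepsilon$ is countable. For each $\tau\in\widehat P\setminus\{0\}$,*
$$\#\{1\le h\le H:h\tau\in D_\varepsilon\}=O\big((\log H)^C\big).$$
*In particular, $\frac1H\sum_{h=1}^H\Phi(h\tau)\to0$.*

*Proof.* A set whose nonzero differences all have scale $k$ has size bounded independently of $k$, because $\Omega$ is compact and avoids $0$. Ramsey's theorem then gives a constant $C'$ with the following property. If each nonzero difference of a set has a scale in a given list of at most $C$ integers, the set has at most $C'$ elements.

By Lemma 7, the map $t\mapsto I(t)$ is therefore at most $C'$-to-one. So $D_\varepsilon$ is countable.

The nonzero differences of the points $h\tau$, for $1\le h\le H$, have norms between $\|\tau\|/H$ and $H\|\tau\|$. Since $A$ contracts exponentially, their scales lie in an interval $I_H$ of length $O(\log H)$. On those points that lie in $D_\varepsilon$, the map $t\mapsto I(t)\cap I_H$ is again at most $C'$-to-one. It takes $O((\log H)^C)$ values. ∎

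## 4. Linear recurrences: proof of Theorem 4(b)

Let $q$ be the characteristic polynomial of $B$. On sequences $t=(t_n)_{n\in\mathbb Z}$ in $\widehat P$, define commuting operators by
$$(tS)_n=t_{n+1},\qquad(tA)_n=t_nA.$$
Let $\mathcal R=\{t:t\,q(S)=0\}$, which is isomorphic to $\widehat P^{\,m}$. By (2), on $\mathcal R$ the operator $S$ is a polynomial in $S^r$ for each $r\ge1$. Therefore
$$\text{an element of }\mathcal R\text{ that vanishes on a progression }n_0+r\mathbb Z\text{ is zero.}\tag{8}$$

Consider the joint eigenvalues $(\beta,\alpha)$ of $(S,A)$ on $\mathcal R$, over the fields $\overline{\mathbb Q}_p$. Say that $(\beta,\alpha)$ has *slope* $b/a$ if $\beta^a=\alpha^b$, where $a\ge1$ and $b\in\mathbb Z$. Since $|\alpha|_p<1$, a pair has at most one slope. Slopes are Galois invariant. Grouping the generalized eigenspaces by slope gives an invariant decomposition
$$\mathcal R=\mathcal R_0\oplus\mathcal R_1\oplus\dots\oplus\mathcal R_l.$$
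Here $\mathcal R_0$ belongs to the pairs without a slope, and the other summands belong to distinct slopes $b_i/a$.

Choose the common denominator $a$ so divisible that $T_i=S^aA^{-b_i}$ is unipotent on $\mathcal R_i$ for each $i\ge1$. For every $h\ge1$, the operator $T_i^h-1$ is then nilpotent on $\mathcal R_i$ and invertible on all the other summands.

**Lemma 9.** *If $t\in\mathcal R_0\setminus\{0\}$, then $\{n\ge0:t_n\in D_\varepsilon\}$ has density zero.*

*Proof.* Since $A$ is a contraction, $Q=(\mathcal R_0\setminus\{0\})/\langle A\rangle$ is compact and metrizable. The shift $S$ induces a homeomorphism of $Q$. For $E\subset\mathcal R_0$, write $[E]$ for the image of $E\setminus\{0\}$ in $Q$.

Suppose the upper density is positive. A limit of empirical measures along the orbit of $t$ is then an $S$-invariant probability measure $\rho$ on $Q$ that gives positive mass to the closed set $[\{s:s_0\in D_\varepsilon\}]$.

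Since $D_\varepsilon$ is countable, some fibre of the map $s\mapsto s_0$ contains an affine subspace $E\subset\mathcal R_0$ with $\rho([E])>0$. Choose such an $E$ of minimal dimension. By Poincaré recurrence, there are $r\ge1$ and $b\in\mathbb Z$ with
$$\rho([E\cap ES^rA^b])>0.$$
By minimality, $ES^rA^b=E$.

The direction space of $E$ is thus invariant under $S^rA^b$, and its elements vanish at index $0$. So they vanish on $r\mathbb Z$, and they are zero by (8). Hence $E$ is a single nonzero vector fixed by $S^rA^b$. This contradicts the definition of $\mathcal R_0$. ∎

Let $\xi$ satisfy (1), and put $\theta=(\xi B^n|_P)_n\in\mathcal R$. For $t\in\mathcal R$ define
$$\Psi(t)=\lim_{L\to\omega}\frac1L\sum_{n=0}^{L-1}\Phi(t_n),$$
where $\omega$ is a nonprincipal ultrafilter. By (7), we can choose $\omega$ so that $\Psi(\theta)>0$.

The function $\Psi$ is nonnegative, positive definite, and invariant under $S$ and $A$. Also $\Psi(0)=1$. By Lemma 9, it vanishes on $\mathcal R_0\setminus\{0\}$.

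Write $\Psi(s-s')=(v_s,v_{s'})$ for unit vectors $v_s$ in a Hilbert space. Then $\Psi(t)$ is the inner product of $\frac1H\sum_{h=0}^{H-1}v_{tT_i^h}$ with $v_0$. Cauchy–Schwarz gives the van der Corput inequality
$$\Psi(t)^2\le\frac1H+\frac2H\sum_{h=1}^{H}\Psi\big(t(T_i^h-1)\big).\tag{9}$$
So if $\Psi(t)>0$, we can replace $t$ by $t(T_i^h-1)$, for some $h\ge1$, and keep $\Psi$ positive. Call this *differencing by $T_i$*.

**Claim.** *If $\Psi(t)>0$ and $t=\sum_it^{(i)}$ with $t^{(i)}\in\mathcal R_i$, then $t^{(0)}=0$, and $t^{(i)}T_i=t^{(i)}$ for all $i\ge1$.*

Differencing sufficiently often by each of $T_1,\dots,T_l$ kills the components in $\mathcal R_1,\dots,\mathcal R_l$. It acts invertibly on $\mathcal R_0$. Since $\Psi$ vanishes on $\mathcal R_0\setminus\{0\}$, we get $t^{(0)}=0$.

Suppose that $t^{(i)}(T_i-1)\ne0$. After differencing by the other $T_j$, we may assume that $t\in\mathcal R_i$ and $t(T_i-1)\ne0$. On $\mathcal R_i$, the operator $T_i^h-1$ is $T_i-1$ times an invertible operator commuting with it. So after differencing by $T_i$ a suitable number of times, we may assume that
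$$s:=t(T_i-1)\ne0,\qquad sT_i=s.$$
Then $t(T_i^h-1)=hs$ and $s_{n+a}=s_nA^{b_i}$. By (8), no $s_n$ is zero. Since $\Phi$ is $A$-invariant,
$$\Psi(hs)=\frac1a\sum_{n=0}^{a-1}\Phi(hs_n).$$
By Proposition 8, the right side of (9) tends to zero as $H\to\infty$. This contradicts $\Psi(t)>0$ and proves the claim.

Apply the claim to $\theta$. It gives $\theta=\sum_{i\ge1}\theta^{(i)}$ with $\theta^{(i)}S^a=\theta^{(i)}A^{b_i}$. Let $q_i$ be the characteristic polynomial of $A^{b_i}$ on $N$. Then $q_i(A^{b_i})$ vanishes on $P$, and hence on $\widehat P$. Put
$$F(z)=(z^a-1)\prod_{i:\,b_i\ne0}q_i(z^a).$$
This polynomial does not depend on $\xi$, and it is $A$-resonant by part (a). We have $\theta F(S)=0$. At index $0$ this says $\xi F(B)|_P=0$, that is, $\xi F(B)N=0$. ∎

## 5. Proof of Theorem 1

We need one ergodic lemma and one algebraic lemma. Both use the fact that the linear parts of $\Lambda$ have connected, hence irreducible, Zariski closure.

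**Lemma 10.** *Let $\mu$ be $\Lambda$-ergodic and let $A,B\in\Lambda$. Let $\mu=\int\nu_x\,d\mu(x)$ be the ergodic decomposition for $A$. Let $H(x)\subset\mathbb Q^m$ be the span of the characters that satisfy (1) with $\nu=\nu_x$. For almost every $x$, the space $H(x)$ contains every $\xi$ with $\widehat\mu(\xi)\ne0$.*

*Proof.* The map $x\mapsto H(x)$ is measurable and $A$-invariant, and it takes countably many values. Let $E=\{x:H(x)=H\}$ have positive measure. Let $f$ be the conditional expectation of $1_E$ on the $B$-invariant sets. For $\eta\in M\setminus H$, the mean ergodic theorem and dominated convergence give
$$\Big|\int f\eta\,d\mu\Big|\le\lim_{L\to\infty}\int_E\frac1L\sum_{n=0}^{L-1}|\widehat{\nu_x}(\eta B^n)|\,d\mu(x)=0.\tag{10}$$

Suppose $\widehat\mu(\xi)\ne0$. Consider the closed convex hull of $\{\xi\circ g:g\in\Lambda\}$ in $L^2(\mu)$. Its element of least norm is invariant, so it is the constant $\widehat\mu(\xi)$. Choose a finite convex combination $\varphi=\sum_ic_i\,\xi\circ g_i$ with
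$$\|\varphi-\widehat\mu(\xi)\|_2<|\widehat\mu(\xi)|\,\mu(E).$$
The same bound holds for $\varphi\circ g$, for every $g\in\Lambda$. Since $\|f\|_2\le1$ and $\int f\,d\mu=\mu(E)$, we get $\int f\cdot(\varphi\circ g)\,d\mu\ne0$.

By (10), every $g\in\Lambda$ therefore satisfies one of the finitely many Zariski closed conditions $\xi g_ig\in H$. By irreducibility, one of these conditions holds for all $g\in\Lambda$. Taking $g=g_i^{-1}$ gives $\xi\in H$. ∎

**Lemma 11.** *Fix $A\in\mathrm{GL}_m(\mathbb Q)$. Let $W$ be a subquotient of the $\Lambda$-module $V$ on which every element of $\Lambda$ has an $A$-resonant minimal polynomial. Then $W$ is a direct sum of modules of rank one and modules on which $\Lambda$ acts through a finite group.*

*Proof.* The number $1$ is at most a simple root of a resonant polynomial. Hence
$$\text{an element that acts unipotently on a submodule of }W\text{ acts trivially on it.}\tag{11}$$

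*Step 1: there are few eigenvalues.* Let $\mathcal E$ be the set of all eigenvalues of elements of $\Lambda$ on $W$. They have degree at most $m$, so only finitely many are roots of unity. Write $\operatorname{ht}$ for the absolute logarithmic height.

Fix an eigenvalue $\alpha$ of $A$ that is not a root of unity, so that $\operatorname{ht}(\alpha)>0$. If $\beta^a=\alpha^b$, then $\operatorname{ht}(\beta)=|b/a|\operatorname{ht}(\alpha)$. Suppose two such elements of $\mathcal E$ have slopes $b/a$ in the same interval of length one. Their ratio then has degree at most $m^2$ and height at most $\operatorname{ht}(\alpha)$. By Northcott's theorem,
$$\text{the number of }\beta\in\mathcal E\text{ with slope in a given unit interval is uniformly bounded.}\tag{12}$$
There are finitely many choices of $\alpha$. So $\mathcal E$ has $O(n)$ elements of height at most $n$.

*Step 2: the action is commutative.* Let $\Lambda_s$ be the image of $\Lambda$ acting on the direct sum of the composition factors of $W$. Its rational span is a semisimple algebra, so the trace form on this span is nondegenerate. Choose a basis $g_1,\dots,g_d\in\Lambda_s$ of the span. An element $g\in\Lambda_s$ is determined by the numbers $\operatorname{tr}(gg_i)$.

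Let $g$ be a word of length at most $n$ in two fixed elements and their inverses. The entries of $gg_i$ have size, and a common denominator, at most $e^{O(n)}$. So its eigenvalues have height $O(n)$. By Step 1, each $\operatorname{tr}(gg_i)$ takes $O(n^m)$ values. There are thus only polynomially many such $g$, and $\Lambda_s$ has no nonabelian free subgroup.

By the Tits alternative [T], a linear group in characteristic zero with no such subgroup is virtually solvable. The Zariski closure of $\Lambda_s$ is connected, so it is solvable. By the Lie–Kolchin theorem, all commutators in $\Lambda$ act unipotently on $W$. By (11), they act trivially.

*Step 3: the decomposition.* The commutative algebra generated by $\Lambda$ on $W$ is a product of local algebras. Let $W=\bigoplus_iW_i$ be the corresponding decomposition. Let $k_i$ be the residue fields and $\chi_i:\Lambda\to k_i^\times$ the induced homomorphisms. The eigenvalues of $g$ on $W_i$ are the conjugates of $\chi_i(g)$. By (11), the group induced by $\Lambda$ on $W_i$ is isomorphic to $\chi_i(\Lambda)$.

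Suppose $\chi_i(\Lambda)$ is infinite. The rational vector space $\chi_i(\Lambda)\otimes\mathbb Q\subset\overline{\mathbb Q}^{\times}\otimes\mathbb Q$ is covered by the finitely many lines spanned by eigenvalues of $A$. So it lies in one of them. The slope is then a homomorphism $\chi_i(\Lambda)\to\mathbb Q$. By (12), it has finite kernel and discrete image, so $\chi_i(\Lambda)$ is virtually cyclic. If $\chi_i(g)$ has infinite order, then $g$ has no root of unity as an eigenvalue on $W_i$. Thus $W_i$ has rank one. ∎

*Proof of Theorem 1.* Since $\Lambda$ is normal of finite index, $\mu$ is the average of finitely many $\Lambda$-ergodic measures, which $\Gamma$ permutes transitively. Fix one of them, $\mu_j$, and put
$$V_G=\{v\in V:\xi v=0\text{ whenever }\widehat{\mu_j}(\xi)\ne0\},\qquad\overline V=V/V_G.$$
The subspace $V_G$ is $\Lambda$-invariant. Let $V_Y\subset V$ be the preimage of the sum of all rank one submodules of $\overline V$. Let $G_j$ and $Y_j$ be the subsolenoids corresponding to $V_G$ and $V_Y$.

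Translation by $G_j$ preserves every Fourier coefficient of $\mu_j$, which gives assertion 1. Assertion 2 holds by definition. The construction is canonical and $\Lambda$ is normal, which gives assertion 4.

For assertion 3, fix $A\in\Lambda$. Replacing $A$ by a power, we may assume that its linear part is nondegenerate. Since $\Lambda$ is countable, almost every $A$-ergodic component $\nu$ of $\mu_j$ satisfies the conclusion of Lemma 10 for all $B\in\Lambda$ at once. Fix such a $\nu$, and let $\overline N$ be the image of $N(\nu)$ in $\overline V$.

For $B\in\Lambda$, define the subspace
$$R(B)=\{v\in\overline V:F(B)v=0\text{ for some }A\text{-resonant }F\}.$$
Choose $r$ so that $B^r$ has nondegenerate linear part. Theorem 4(b) and Lemma 10, applied to $B^r$, give a resonant $F$ such that $\xi F(B^r)N(\nu)=0$ whenever $\widehat{\mu_j}(\xi)\ne0$. Thus $F(B^r)\overline N=0$, and so $\overline N\subset R(B)$.

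It follows that $\overline N\subset W:=\bigcap_{B\in\Lambda}R(B)$. Since $gR(B)=R(gBg^{-1})$, the space $W$ is a $\Lambda$-submodule. Lemma 11 applies to it.

By Theorem 4(a), $A$ has no root of unity as an eigenvalue on $\overline N$. So $\overline N$ projects to zero in each summand of $W$ on which $\Lambda$ acts through a finite group. The other summands have rank one. Therefore $N(\nu)\subset V_Y$.

By Theorem 4(a) again, every character of $X/Y_j$ is Pinsker measurable for $\nu$. So $A$ has zero entropy on $(X/Y_j,\nu)$. Integrating over the ergodic components proves assertion 3. ∎

## 6. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* The composition factors of a rank one module have rank one. So if $V$ has no such factor, then $Y_j=G_j$ in Theorem 1, and property (R) holds.

For the converse, let $\Gamma$ consist of automorphisms. Let $Z_0\subset Z$ be $\Lambda$-invariant subsolenoids such that $X'=Z/Z_0$ corresponds to a composition factor $W$ of rank one. Choose $T\in\Lambda$ with no root of unity as an eigenvalue on $W$.

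For each $r\ne0$, the elements of $\Lambda$ that act on $W$ as powers of $T^r$ form a subgroup of finite index. It has the same Zariski closure as $\Lambda$. So every nonzero power of $T$ is irreducible on $W$, and hence every such power is nondegenerate there.

*Step 1: a non-Haar measure of positive entropy on $X'$.* By Kronecker's theorem and the product formula, the stable space $U$ of $T$ on $X'$ is nonzero. Let $\mathcal B$ be its closed unit ball, and choose three disjoint translates $u_i+\mathcal B$ in $U$. By Lemma 5, they are disjoint compact subsets of $X'$. In a translation invariant metric, their mutual distances exceed some $2\delta>0$. Replace $T$ by a large negative power, so that $T\mathcal B$ contains all three.

Let $O\subset X'$ be the open $\delta$-ball about $0$. The image under $T$ of any translate of $\mathcal B$ contains two translates of $\mathcal B$ that avoid $O$ and are more than $2\delta$ apart. Iterating this binary choice shows that the compact forward invariant set
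$$\{x\in X':T^nx\notin O\text{ for all }n\ge1\}$$
has topological entropy at least $\log2$. By the variational principle, there is a $T$-ergodic measure $\nu$ on $X'$ with positive entropy and $\nu(O)=0$. Haar measure is also ergodic, so the two measures are mutually singular.

*Step 2: a measure on $X$.* Let $\Lambda_1\subset\Lambda$ be the finite index subgroup of elements that act on $X'$ as powers of $T$. The $Z_0$-invariant lift of $\nu$ to $Z$ is $\Lambda_1$-invariant. Choose a $\Lambda_1$-ergodic component $\widetilde\nu$ of this lift that projects to $\nu$. The average $\mu$ of the finitely many $\Gamma$-translates of $\widetilde\nu$ is $\Gamma$-ergodic.

*Step 3: $\mu$ fails (R).* Suppose that $\mu$ has property (R), with data $\Lambda',\mu_j,G_j$. Choose $j$ such that $\mu_j$ is not singular to $\widetilde\nu$. Let $\sigma$ be the image of $\mu_j|_Z$ on $X'$. It is not singular to $\nu$. Put $H=G_j\cap Z$, and let $T'\in\Lambda'$ be a positive power of $T$.

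If $H$ mapped onto $X'$, then $\sigma$ would be a multiple of Haar measure, which is singular to $\nu$. So some nontrivial character $\xi$ of $X'$ is trivial on the image of $H$. Since $Z/H$ embeds equivariantly in $X/G_j$, the character $\xi$ generates a factor of zero entropy for $T'$ and the normalization of $\sigma$.

One of the finitely many $T'$-ergodic components $\nu'$ of $\nu$ is not singular to $\sigma$. By ergodicity, it is dominated by a multiple of $\sigma$. Thus $\xi$ is Pinsker measurable for $\nu'$. By Theorem 4(a), $N(\nu')$ is a proper $T'$-invariant subspace of $W$, so it is zero. Then all characters of $X'$ are Pinsker measurable, and $h_{\nu'}(T')=0$. But $h_{\nu'}(T')=h_\nu(T')>0$, a contradiction. ∎

*Proof of Corollary 3.* A nontrivial character of $X_1$ with finite $\Lambda$-orbit would give a composition factor with finite action. So Haar measure on $X_1$ is $\Lambda$-ergodic.

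Next, on every nonzero quotient of $V_1$, some element of $\Lambda$ has an eigenvalue that is not a root of unity. Otherwise the characteristic polynomial would take finitely many values on $\Lambda$, and would be constant by connectedness. All elements would be unipotent, and Kolchin's theorem would give a trivial composition factor. So on every nontrivial $\Lambda$-quotient of $X_1$, some element has positive entropy for Haar measure.

By ergodic decomposition, it suffices to treat a $\Lambda$-ergodic measure on $X_1\times X_2$ whose first marginal is Haar measure. Let $G\subset Y$ be given by Theorem 1, and let $\pi_1,\pi_2$ be the projections.

The quotient $X_1/\pi_1(Y)$ has zero entropy for every element, so it is trivial. Then $V_1/\pi_1(V_G)$ is a quotient of $V_Y/V_G$. Its composition factors have rank one, so it is zero. Now Goursat's lemma gives
$$V_1/(V_1\cap V_G)\cong\pi_2(V_G)/(V_2\cap V_G).$$
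Since $V_1$ and $V_2$ have no common composition factor, $V_1\subset V_G$. The measure is therefore invariant under translation by $X_1\times\{0\}$, so it is a product. ∎

## References

- [BQ] Y. Benoist and J.-F. Quint, *Mesures stationnaires et fermés invariants des espaces homogènes*, Ann. of Math. 174 (2011).
- [BHR] F. Blanchard, B. Host and S. Ruette, *Asymptotic pairs in positive-entropy systems*, Ergodic Theory Dynam. Systems 22 (2002), 671–686.
- [BFLM] J. Bourgain, A. Furman, E. Lindenstrauss and S. Mozes, *Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus*, J. Amer. Math. Soc. 24 (2011), 231–280.
- [EL] M. Einsiedler and E. Lindenstrauss, *Rigidity properties for commuting automorphisms on tori and solenoids*, Ergodic Theory Dynam. Systems 42 (2022), 691–736; arXiv:2101.11120.
- [HS] W. He and N. de Saxcé, *Semisimple random walks on the torus*, arXiv:2204.11453.
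- [Ho1] M. Hochman, *A short proof of Host's equidistribution theorem*, arXiv:2103.08938.
- [Ho2] M. Hochman, *Dense ×b-orbits from ×a-invariant sets and measures, in zero entropy*, arXiv:2609.21481.
- [Hos] B. Host, *Nombres normaux, entropie, translations*, Israel J. Math. 91 (1995).
- [J] A. Johnson, *Measures on the circle invariant under multiplication by a nonlacunary subsemigroup of the integers*, Israel J. Math. 77 (1992).
- [JR] A. Johnson and D. Rudolph, *Convergence under ×q of ×p invariant measures on the circle*, Adv. Math. 115 (1995).
- [KS] A. Katok and R. Spatzier, *Invariant measures for higher-rank hyperbolic abelian actions*, Ergodic Theory Dynam. Systems 16 (1996); corrections, 18 (1998).
- [R] D. Rudolph, *×2 and ×3 invariant measures and entropy*, Ergodic Theory Dynam. Systems 10 (1990).
- [T] J. Tits, *Free subgroups in linear groups*, J. Algebra 20 (1972).
- [W] Z. Wang, *Multi-invariant measures and subsets on nilmanifolds*, arXiv:1309.6223.
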